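\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cG}{\overline{G}}
\newcommand{\bt}{b^{(2)}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}

\title{The first $\ell^2$-Betti number and Poincar\'e duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

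\begin{document}

\begin{abstract}
We prove that the first $\ell^2$-Betti number of a Poincar\'e-duality group of dimension at least $3$ vanishes. It follows that the Singer conjecture holds for all $\PD^3$ and $\PD^4$ groups, and that every closed oriented aspherical $4$-manifold satisfies $\chi\geq|\sigma|$. In particular, the Hopf--Thurston conjecture holds in dimension $4$. The proof uses a compactification by electrical potentials. This also shows that every finitely presented group with positive first $\ell^2$-Betti number is a non-elementary convergence group, and hence acylindrically hyperbolic.
\end{abstract}

\maketitle

\section{Introduction}

One of the strongest constraints that the topology of a $3$-manifold places on its fundamental group is the following theorem of Lott and L\"uck \cite{LL}, which relies on geometrisation.

\begin{theorem}[Lott--L\"uck]\label{thm:LL}
If $M$ is a closed aspherical $3$-manifold, then all the $\ell^2$-Betti numbers of $\pi_1(M)$ vanish.
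\end{theorem}

There are two reasons to ask how much of this follows from Poincar\'e duality alone.

\begin{enumerate}
\item Wall \cite{Wall} asked whether every $\PD^3$ group is the fundamental group of a closed aspherical $3$-manifold. Approaches by fibring start from the vanishing of first homology with completed coefficients. In the coarse fibring theorem of Heim--Thomas \cite{HT}, this is Novikov homology, and its vanishing comes from a quasimorphism with coarsely connected quasikernel. In Kielak's virtual fibring theorem \cite{Kie}, it is $\ell^2$-homology. One would like to know that the latter hypothesis is automatic.

\item The Singer conjecture predicts that the $\ell^2$-Betti numbers of a closed aspherical $n$-manifold vanish outside degree $n/2$; see \cite[Chapter 11]{Lueck}. It implies the Hopf--Thurston conjecture that $(-1)^{n/2}\chi\geq0$ for $n$ even. In dimension $4$, where geometrisation is unavailable, the Singer conjecture is equivalent to the vanishing of the first $\ell^2$-Betti number.
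\end{enumerate}

We prove this vanishing using only a small part of Poincar\'e duality.

\begin{thmx}\label{thm:main}
Let $R$ be a nonzero commutative ring and $G$ be a torsion-free group of type $\FP_2(R)$. If
\[H^1(G;R[G])=H^2(G;R[G])=0,\]
then $\bt_1(G)=0$.
\end{thmx}

Free groups and surface groups show that neither cohomological hypothesis can be dropped. Our main application is the following.

\begin{thmx}\label{thm:singer}
If $G$ is a $\PD^n$ group with $n\geq3$, then $\bt_1(G)=\bt_{n-1}(G)=0$. In particular, the following hold.
\begin{enumerate}
\item All the $\ell^2$-Betti numbers of a $\PD^3$ group vanish.
\item The $\ell^2$-Betti numbers of a $\PD^4$ group vanish outside degree $2$.
\item Every closed aspherical $4$-manifold $M$ satisfies $\chi(M)\geq0$. If $M$ is oriented, then $\chi(M)\geq|\sigma(M)|$.
\end{enumerate}
\end{thmx}

The last inequality is the one conjectured by Gromov and L\"uck. Earlier results of this kind require extra structure. The inequality $\chi\geq0$ for nonpositively curved $4$-manifolds is due to Milnor and Chern \cite{Chern}. Vanishing theorems for $\ell^2$-Betti numbers were proved by Donnelly--Xavier \cite{DX} under pinched negative curvature, by Gromov \cite{Gro89,Gro91} for K\"ahler manifolds, and by Davis--Okun \cite{DO} and Okun--Schreve \cite{OS} for Coxeter groups in dimension at most $4$. To our knowledge, part (2) is new even for fundamental groups of nonpositively curved $4$-manifolds. Part (1) gives a proof of Theorem \ref{thm:LL} that does not use geometrisation.

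The first step towards Theorem \ref{thm:main} needs no cohomological vanishing.

\begin{thmx}\label{thm:convergence}
Let $G$ be a group of type $\FP_2(R)$, for instance a finitely presented group. If $\bt_1(G)>0$, then $G$ acts as a non-elementary convergence group on a compact metrisable space. In particular, $G$ is acylindrically hyperbolic.
\end{thmx}

This answers a question of Osin \cite{Osin15}, who obtained acylindrical hyperbolicity for finitely presented groups with $\bt_1>0$ that virtually map onto $\Z$. Finite generation is not enough, as there are finitely generated torsion groups with $\bt_1>0$ \cite{Osin09}.

The space in Theorem \ref{thm:convergence} is the boundary $Z$ obtained by compactifying $G$ with the potentials of unit electrical currents. The level sets of these potentials are connected, by an observation of Tim\'ar \cite{Timar}. The classical length--area method therefore applies to them, much as it does on planar graphs \cite{BS}.

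Generic level sets of two potentials have finite intersection. If $H^2(G;R[G])=0$, it follows that a level set can be broken into small pieces, each of which still separates $G$. Thus $Z$ resembles a tree. We show that its cut points are nevertheless discretely arranged, and that the pieces between them cannot be separated by small sets. These facts are incompatible.

Several ideas in this outline have precedents. Products of $\ell^2$-forms are used in Gromov's theorem on K\"ahler groups \cite{Gro89}. Quotients of the boundary defined by $\ell^p$-cohomology were studied by Bourdon--Kleiner \cite{BK} for hyperbolic groups. The alternative between cut points and local connectedness is modelled on Bestvina--Mess \cite{BM}. Our analysis of cut points follows the pattern set by Bowditch \cite{Bow2} and Swarup \cite{Swarup}, with the vanishing of $H^2(G;R[G])$ taking the place of the Rips machine.

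Section \ref{sec:prelim} collects background material. In Section \ref{sec:dipoles} we construct $Z$ and prove Theorem \ref{thm:convergence}. Section \ref{sec:cut} concerns the cut points of $Z$, and Section \ref{sec:subgroup} produces a subgroup whose limit set they do not separate. We deduce a form of local connectedness in Section \ref{sec:local}, and prove Theorems \ref{thm:main} and \ref{thm:singer} in Section \ref{sec:vanishing}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
Poincar\'e-duality groups are taken over $\Z$ and need not be finitely presented. Throughout, $R$ is a nonzero commutative ring and $G$ is an infinite group of type $\FP_2(R)$. We fix the $2$-skeleton $X$ of a Rips complex of $G$, with parameter so large that $X$ is connected, $H_1(X;R)=0$, and every edge lies in a triangle. Its vertex set is $G$, and $G$ acts on the left. Distances in $G$ are measured in the $1$-skeleton of $X$, and $|x|$ is the distance from $x$ to $1$.

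A set of vertices is \emph{connected} if it spans a connected subgraph. A set of edges is \emph{connected} if any two of its members are joined by a chain of members in which consecutive ones lie in a common triangle.

\subsection{Walls}
We write $\delta$ for the coboundary on $R$-valued cochains of $X$. Every $1$-cocycle is a coboundary. The \emph{wall} of a function $f\colon G\to R$ is the support of $\delta f$, and the wall of a subset $A\subseteq G$ is that of $\one_A$. The following is Tim\'ar's observation \cite{Timar}.

\begin{lemma}\label{lem:timar}
If $A$ and $G\setminus A$ are connected, then so is the wall of $A$.
\end{lemma}

\begin{proof}
The restriction of $\delta\one_A$ to a component of the wall is a cocycle, and so equals $\delta f$ for some $f$. This function is constant on $A$ and on $G\setminus A$, and the two constants differ by $1$. Hence the component is the whole wall.
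\end{proof}

The hypotheses of Theorem \ref{thm:main} will be used in the following form.

\begin{lemma}\label{lem:cap}
Suppose that $G$ is torsion-free and $H^1(G;R[G])=H^2(G;R[G])=0$.
\begin{enumerate}
\item Every finitely supported $1$-cocycle is the coboundary of a finitely supported function. In particular, a function with finite wall is constant outside a finite set.
\item If $\alpha$ is a $1$-cochain and $\delta\alpha$ is finitely supported, then there is a finitely supported $1$-cochain $\theta$ with $\delta\theta=\delta\alpha$. In particular, $\alpha$ agrees with a coboundary outside a finite set.
\end{enumerate}
\end{lemma}

\begin{proof}
The chain complex of $X$ is the beginning of a free resolution of $R$ over $R[G]$. Applying $\mathrm{Hom}_{R[G]}(-,R[G])$ gives the finitely supported cochains of $X$ in degrees at most $2$. This proves (1). For (2), note that $\delta\alpha$ vanishes on every $2$-cycle of $X$, so it is a cocycle for the full resolution.
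\end{proof}

\subsection{Dirichlet functions}
For $f\colon G\to\R$ and an oriented edge $e$ from $e^-$ to $e^+$, put $\nabla f(e)=f(e^+)-f(e^-)$. Norms and inner products of real $1$-cochains are those of $\ell^2$, each edge being counted once. Let $\D$ be the space of functions with $\|\nabla f\|<\infty$, and $\D_0$ the subspace of finitely supported functions. Then $\nabla\D$ is a Hilbert space, and $\bt_1(G)>0$ if and only if $\nabla\D_0$ is not dense in it \cite{BV}.

We write $\osc(f,A)$ for the diameter of $f(A)$, and $\osc_\sigma f$ for the oscillation of $f$ on a triangle $\sigma$. If every edge lies in at most $\kappa$ triangles, then
\begin{equation}\label{eq:osc}
\sum_\sigma(\osc_\sigma f)^2\leq\kappa\|\nabla f\|^2 .
\end{equation}
For a compact interval $I$, the \emph{truncation} $f_I$ is the composition of $f$ with the closest-point projection $\R\to I$.

\subsection{Convergence groups}
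An action on a compact metrisable space is a \emph{convergence action} if every sequence of distinct elements has a subsequence that converges to a point $\xi$ locally uniformly on the complement of a point $\zeta$. Such points $\xi$ form the \emph{limit set}. The group is \emph{non-elementary} if the limit set has more than two points. We use the following standard facts \cite{Tuk94,Tuk98,Bow1}.

\begin{itemize}
\item[(C1)] The fixed points of an element $h$ of infinite order are $h^+$ and $h^-$, where $h^n\to h^+$ locally uniformly away from $h^-$. The element is \emph{parabolic} if $h^+=h^-$, and \emph{loxodromic} otherwise.
\item[(C2)] The stabiliser of a fixed point of a loxodromic element is virtually cyclic. So is a group whose limit set has exactly two points.
\item[(C3)] A non-elementary group acts minimally on its limit set. Given two open sets meeting the limit set, there is a loxodromic element with $h^-$ in the first and $h^+$ in the second.
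\item[(C4)] A fixed point $p$ of a parabolic element is not conical. That is, if $g_n\to\xi$ locally uniformly away from some point, then $g_np\to\xi$.
\end{itemize}

\section{Dipoles and a convergence action}\label{sec:dipoles}

In this section we compactify $G$ and prove Theorem \ref{thm:convergence}. No assumption is made on torsion or cohomology.

For $x,y\in G$, the Riesz representation theorem gives a function $v_{xy}\in\D$, unique up to an additive constant, such that
\[\langle\nabla v_{xy},\nabla f\rangle=f(x)-f(y)\qquad\text{for all }f\in\D.\]
We call it the \emph{dipole} with \emph{poles} $x$ and $y$. It is the potential of the free unit current from $x$ to $y$; see \cite[Chapter 9]{LP}. We write $v_x=v_{x1}$ and $u_e=v_{e^+e^-}$, both normalised to vanish at $1$, and put $b(x)=\nabla v_x$. Then $\nabla u_e$ is the orthogonal projection to $\nabla\D$ of the unit cochain on $e$, and
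\begin{equation}\label{eq:identities}
b(x)(e)=u_e(x),\qquad v_x(y)=\langle b(x),b(y)\rangle,\qquad b(gx)=b(g)+g\cdot b(x),
\end{equation}
where $g\cdot{}$ denotes translation of cochains. Each dipole is, up to a constant, a finite sum of the functions $u_e$.

\begin{lemma}\label{lem:dipole}
Let $w=v_{xy}$.
\begin{enumerate}
\item Each nonempty set $\{w>t\}$ is connected and contains $x$. Each nonempty set $\{w<t\}$ is connected and contains $y$.
\item We have $\osc(u_e,G)\leq1$ and $|\nabla w(e)|\leq1$ for every edge $e$.
\item We have $\|\nabla w_I\|^2\leq|I|$ for every compact interval $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $A$ is a component of $\{w>t\}$ not containing $x$, and put $f=(w-t)\one_A$. On each edge, $\nabla f$ lies between $0$ and $\nabla w$. Hence
\[\|\nabla f\|^2\leq\langle\nabla w,\nabla f\rangle=-f(y)\leq0,\]
so $f$ is constant. This is absurd, as $f$ is positive on $A$ and vanishes at $x$. The second half of (1) is symmetric.

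By (1), $\osc(u_e,G)=\nabla u_e(e)=\|\nabla u_e\|^2\leq1$. As $\nabla w(e)=u_e(x)-u_e(y)$, we obtain (2). Finally, $\|\nabla w_I\|^2\leq\langle\nabla w,\nabla w_I\rangle=w_I(x)-w_I(y)\leq|I|$.
\end{proof}

The next lemma is the length--area inequality on which this section depends.

\begin{lemma}\label{lem:lengtharea}
Let $v$ and $w$ be dipoles and $I=[s,s']$ be an interval. If both poles of $v$ lie in $\{w\leq s\}$, then
\[|I|\cdot\osc(v,\{w>s'\})\leq\sum_\sigma\osc_\sigma w_I\cdot\osc_\sigma v.\]
\end{lemma}

\begin{proof}
We may assume that $\{w>s'\}$ is nonempty. Let $t\in I$ not be a value of $w$, and put $A=\{w>t\}$. By Lemmata \ref{lem:timar} and \ref{lem:dipole}, the wall of $A$ is connected. The oscillation of $v$ on the endpoints of its edges is therefore at most $\sum\osc_\sigma v$, where the sum is over the triangles meeting both $A$ and $G\setminus A$.

Let $z\in A$ and $\epsilon>0$. By Lemma \ref{lem:dipole}(1), $z$ is joined to one pole of $v$ inside $\{v>v(z)-\epsilon\}$, and to the other inside $\{v<v(z)+\epsilon\}$. Both paths cross the wall of $A$. Hence the same sum bounds $\osc(v,A)$. Now integrate over $t\in I$.
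\end{proof}

\begin{definition}
Let $\cG$ be the closure of $b(G)$ in the space of $1$-cochains with values in $[-1,1]$, with the topology of edgewise convergence. We identify $G$ with $b(G)$ and put $Z=\cG\setminus G$.
\end{definition}

By \eqref{eq:identities}, every dipole extends continuously to $\cG$, and $G$ acts on $\cG$ by the homeomorphisms $g\zeta=b(g)+g\cdot\zeta$. The cochain $\nabla\one_{\{x\}}$ is finitely supported and equal to its own projection to $\nabla\D$, so $\one_{\{x\}}$ is a finite sum of dipoles up to a constant. Hence $b$ is injective and the points of $G$ are isolated in $\cG$.

A set of vertices \emph{accumulates} at $z\in Z$ if $z$ lies in its closure. For a set of edges, we apply this to their endpoints. As $\nabla u_e$ tends to $0$ at infinity,
\begin{equation}\label{eq:perspective}
\text{if }x_n\in G\text{ and }x_n\to z\in Z,\text{ then }x_ny\to z\text{ for every }y\in G.
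\end{equation}

\begin{proposition}\label{prop:holder}
There are a compatible metric $\rho$ on $\cG$ and constants $K,c>0$ such that
\[\rho(x,\zeta)\leq K\exp(-c\,v_x(\zeta))\qquad\text{for all }x\in G\text{ and }\zeta\in\cG.\]
\end{proposition}

\begin{proof}
Fix $x\in G$ and an edge $e$, and write $|e|=\max|e^\pm|$. Put $w=v_x$ and $m(t)=\osc(u_e,\{w>t\})$. Then $m$ is non-increasing and at most $1$. The poles of $u_e$ lie in $\{w\leq|e|\}$.

Let $t\geq|e|$, and put $\chi=(w-t)_{[0,1]}$ and $f=u_e-u_e(x)$. Expanding edge by edge gives
\[\|\nabla(\chi f)\|^2=\langle\nabla f,\nabla(\chi^2f)\rangle+\sum_{a}f(a^+)f(a^-)\,\nabla\chi(a)^2,\]
the sum being over the edges $a$. The first term is zero, as $\chi^2f\in\D$ vanishes at both poles of $u_e$. If $\nabla\chi(a)\neq0$, then $a^\pm$ and $x$ lie in $\{w>t-1\}$, so $|f(a^\pm)|\leq m(t-1)$. As $\|\nabla\chi\|\leq1$, we obtain $\|\nabla(\chi f)\|\leq m(t-1)$.

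Let $I=[t+2,t+2+\ell]$, where $\ell=4\kappa^2$. On a triangle with $\osc_\sigma w_I\neq0$ we have $\chi=1$. Lemma \ref{lem:lengtharea}, \eqref{eq:osc} and the Cauchy--Schwarz inequality therefore give
\[\ell\,m(t+2+\ell)\leq\kappa\|\nabla w_I\|\,\|\nabla(\chi f)\|\leq\kappa\sqrt\ell\,m(t-1).\]
Thus $m(t+2+\ell)\leq m(t-1)/2$. Iterating, we find $K_0,c>0$ depending only on $\kappa$ such that
\[|u_e(x)-u_e(y)|\leq m(w(y)-1)\leq K_0\exp(c|e|-c\,w(y))\]
for all $y\in G$. The same bound holds for $y\in\cG$ by continuity. Now put $\rho(\xi,\zeta)=\sum_e\lambda^{|e|}|u_e(\xi)-u_e(\zeta)|$, with $\lambda>0$ so small that $\sum_e\lambda^{|e|}\exp(c|e|)$ converges.
\end{proof}

We fix this metric, and write $B(\zeta,\epsilon)$ for its open balls.

\begin{proposition}\label{prop:convergence}
For every $\epsilon>0$, all but finitely many $g\in G$ map $\cG\setminus B(g^{-1},\epsilon)$ into $B(g,\epsilon)$. In particular, $G$ acts on $\cG$ as a convergence group with limit set $Z$.
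\end{proposition}

\begin{proof}
By compactness and density of $G$, it suffices to prove the following. If $g_n\to\xi\in Z$ and $g_n^{-1}\to\zeta$, and $x_n\in G$ converges to a point $z\neq\zeta$, then $g_nx_n\to\xi$.

Choose a dipole $w$ and a nondegenerate interval $I=[s,s']$ with $w(\zeta)<s$ and $s'<w(z)$. Fix an edge $e$ and put $f_n(x)=u_e(g_nx)$. This is a dipole whose poles $g_n^{-1}e^\pm$ converge to $\zeta$. For large $n$, Lemma \ref{lem:lengtharea} gives
\[|I|\cdot\osc(f_n,\{w>s'\})\leq\sum_\sigma\osc_\sigma w\cdot\osc_{g_n\sigma}u_e.\]
The right-hand side tends to $0$, because both factors are square-summable and the action on triangles is proper. Fix a vertex $y\in\{w>s'\}$. Then $u_e(g_nx_n)-u_e(g_ny)\to0$, while $g_ny\to\xi$ by \eqref{eq:perspective}. As $e$ was arbitrary, $g_nx_n\to\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convergence}]
Suppose that $Z$ is a single point $z$. For each edge $e$ and each $\epsilon>0$, the function $u_e$ differs from its truncation to $[u_e(z)-\epsilon,u_e(z)+\epsilon]$ by a finitely supported function. By Lemma \ref{lem:dipole}(3), $\nabla u_e$ lies in the closure of $\nabla\D_0$. These vectors span a dense subspace of $\nabla\D$, so $\bt_1(G)=0$.

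If $Z$ has two points, then $G$ is virtually cyclic by (C2), and again $\bt_1(G)=0$. Hence the action is non-elementary. Sun \cite{Sun} proved that every non-elementary convergence group is acylindrically hyperbolic.
\end{proof}

We shall also need to know that $\cG$ is locally connected in a coarse sense.

\begin{lemma}\label{lem:values}
If the wall of $f\colon G\to R$ does not accumulate at $z\in Z$, then $f$ is constant on the vertices in some neighbourhood of $z$.
\end{lemma}

\begin{proof}
Otherwise there is a set $V\subseteq R$ such that both $A=f^{-1}(V)$ and $G\setminus A$ accumulate at $z$. Choose a Lipschitz function $\chi$ of finitely many dipoles that equals $1$ near $z$ and vanishes on the endpoints of the wall of $A$. Then $\psi=\chi\one_A$ lies in $\D$, and the support $Y$ of $\nabla\psi$ does not accumulate at $z$.

By Proposition \ref{prop:holder}, there is $T$ such that $0\leq v_x\leq T$ on the endpoints of $Y$ for all vertices $x$ near $z$. By Lemma \ref{lem:dipole}(3), the restrictions $b(x)|_Y$ are then bounded in $\ell^2$. They converge edgewise as $x\to z$, and hence weakly. So $\psi(x)=\psi(1)+\langle b(x),\nabla\psi\rangle$ has a limit at $z$, a contradiction.
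\end{proof}

Thus $f$ has \emph{boundary values}. They form a locally constant function on the open set of points of $Z$ at which the wall of $f$ does not accumulate.

\section{Cut points in the boundary}\label{sec:cut}

In this section we show that the cut points of $Z$, if there are any, are discretely arranged.

\begin{convention}\label{conv}
Until the end of the proof of Theorem \ref{thm:main}, we suppose for a contradiction that $G$ satisfies the hypotheses of that theorem and that $\bt_1(G)>0$.
\end{convention}

By \eqref{eq:perspective}, a partition of $Z$ into two nonempty closed sets would give a partition of $G$ into two infinite sets with finite wall. This contradicts Lemma \ref{lem:cap}(1), so $Z$ is a nondegenerate continuum. By (C3), any proper closed subset of $Z$ can be translated into any nonempty open subset.

A \emph{branch} with \emph{root} $p\in Z$ is a nonempty proper clopen subset $E$ of $Z\setminus\{p\}$. The roots of branches are exactly the cut points of $Z$. The closure $\overline E=E\cup\{p\}$ is connected \cite[Proposition 6.3]{Nadler}, and $E^*=Z\setminus\overline E$ is a branch with the same root. We write $E\prec F$ if $\overline E\subseteq F$.

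\begin{lemma}\label{lem:nested}
If $E$ and $F$ are branches with distinct roots, then $E\prec F$, or $F\prec E$, or $\overline E\cap\overline F=\emptyset$, or $E\cup F=Z$.
\end{lemma}

\begin{proof}
Let $E_1\in\{E,E^*\}$ miss the root of $F$, and let $F_1\in\{F,F^*\}$ miss the root of $E$. The connected set $\overline{E_1}$ avoids the root of $F$ and meets $F_1^*$, so it lies in $F_1^*$. The four choices of $E_1$ and $F_1$ give the four alternatives.
\end{proof}

Assume for the rest of this section that $Z$ has a cut point. A \emph{frame} is a triple of non-cut points $\xi_i\in B_i$, where $B_1,B_2,B_3$ are branches with disjoint closures. Every nondegenerate continuum has a non-cut point \cite[Theorem 6.6]{Nadler}, so non-cut points are dense by minimality. In particular, frames exist. We fix one, and define the \emph{hat} of a subset $Y\subseteq Z$ to be
\[\widehat Y=\{x\in G:\text{at least two of }x\xi_1,x\xi_2,x\xi_3\text{ lie in }Y\}.\]
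This operation is equivariant and monotone. Disjoint sets have disjoint hats. If two sets cover $Z$, then their hats cover $G$. For a branch $E$ we have $\widehat{E^*}=G\setminus\widehat E$.

By Proposition \ref{prop:convergence}, at least two of the points $x\xi_i$ are close to $x$ when $|x|$ is large. So all vertices near an interior point of $Y$ lie in $\widehat Y$. It follows that, for a branch $E$, the wall of $\widehat E$ accumulates only at the root. In particular,
\begin{equation}\label{eq:finite}
\text{if $E$ and $F$ have distinct roots, the walls of $\widehat E$ and $\widehat F$ share finitely many edges.}
\end{equation}

\begin{lemma}\label{lem:rigid}
Let $P_1\prec P_2\prec\cdots$ be branches whose union $P$ misses at least two points of $Z$. Then the stabiliser of $P$ is trivial.
\end{lemma}

\begin{proof}
Suppose that $h\neq1$ preserves $P$. For large $k$, the branches $P_k$ and $hP_k$ meet, and they do not cover $Z$. The roots of the $P_k$ are distinct and $h$ fixes at most two of them. By Lemma \ref{lem:nested}, after inverting $h$ if necessary, we have $hP_k\prec P_k$ for some $k$. Hence $h^+\in\overline{P_k}\subseteq P$. But the closed invariant set $Z\setminus P$ contains a point other than $h^-$, and so contains $h^+$.
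\end{proof}

\begin{proposition}\label{prop:acc}
There is no sequence of branches $E_1\prec E_2\prec\cdots$ whose union misses a nonempty open subset of $Z$.
\end{proposition}

\begin{proof}
Suppose that such a sequence misses the open set $O$. Discarding terms, we may assume that for each $n$ there are branches $F,F'$ with $E_n\prec F\prec F'\prec E_{n+1}$. We shall construct a finitely supported cocycle whose sum along a proper line is $1$, contradicting Lemma \ref{lem:cap}(1).

\emph{Step 1: truncating a wall.} Let $W_n$ be the set of edges from $\widehat{E_n}$ to $\widehat{E_{n+1}^*}$, which is finite by \eqref{eq:finite}. We regard subsets of $W_n$ as cochains, with value $1$ on edges so oriented. The $W_n$ converge edgewise to the wall $W$ of $\bigcup_n\widehat{E_n}$.

Choose a loxodromic element $h$ with $h^-\in E_1$ and $h^+\in O$, and an $h$-invariant edge path $\gamma$ running from $h^-$ to $h^+$. Vertices near $h^-$ lie in every $\widehat{E_n}$, and vertices near $h^+$ lie in none. Hence $W(\gamma)=1$. Moreover, for each $r$, only finitely many edges within distance $r$ of $\gamma$ belong to $\bigcup_nW_n$.

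The finite components of $W$ are finitely supported cocycles, so they have sum $0$ along $\gamma$. Let $S_n$ be the union of those components of $W_n$ that contain an edge of $\gamma$ lying in an infinite component of $W$. Then $S_n(\gamma)=1$ for large $n$, and the size of the smallest component of $S_n$ tends to infinity.

For disjoint sets $A,A'\subseteq G$, call an ordered triangle $(x,y,z)$ an \emph{$(A,A')$-fork} if $x\in A$, $y\in A'$ and $z\notin A\cup A'$. The cochain $\delta S_n$ is supported on $(\widehat{E_n},\widehat{E_{n+1}^*})$-forks. These leave every finite set as $n\to\infty$. Each contains an edge of $W_n$, so their distance from $\gamma$ tends to infinity.

Let $\Sigma$ be a finite set of representatives for the orbits of ordered triangles. Call $g^{-1}S_n$ a \emph{normalised translate} if $g\sigma$ is a fork in the support of $\delta S_n$ for some $\sigma\in\Sigma$. Let $\mathcal L$ be the compact set of edgewise limits of normalised translates as $n\to\infty$.

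\emph{Step 2: if $S\in\mathcal L$, then $\delta S$ is finitely supported.} Write $S=\lim g_k^{-1}S_{n_k}$, and put $P_k=g_k^{-1}E_{n_k}$ and $Q_k=g_k^{-1}E_{n_k+1}^*$. After passing to a subsequence, $\widehat{P_k}\to A$ and $\widehat{Q_k}\to A'$ pointwise, and a single $\sigma\in\Sigma$ is a $(\widehat{P_k},\widehat{Q_k})$-fork for every $k$. Then $S$ is an infinite set of edges from $A$ to $A'$, and $\delta S$ is supported on $(A,A')$-forks. By \eqref{eq:finite},
\begin{equation}\label{eq:between}
\text{no two branches with distinct roots have hats that contain $A$ and miss $A'$.}
\end{equation}

For an $(A,A')$-fork $\tau=(x,y,z)$, let $\F(\tau)$ be the set of branches $E$ with $x\in\widehat E$ and $y,z\notin\widehat E$. For large $k$, the triangle $\tau$ is a $(\widehat{P_k},\widehat{Q_k})$-fork, so $P_k\in\F(\tau)$. Lemma \ref{lem:nested} has two consequences. Members of $\F(\tau)$ with distinct roots are comparable under $\prec$. Also, for such $k$, a member of $\F(\tau)$ is disjoint from $Q_k$ unless they have the same root. As $Q_k$ cannot have two roots,
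\begin{equation}\label{eq:miss}
\text{if $E\prec E'$ both lie in $\F(\tau)$, then $\widehat E$ misses $A'$.}
\end{equation}

Passing to a further subsequence, we may assume that $(P_k)$ has constant root, or is strictly increasing, or is strictly decreasing. We do the same for $(Q_k)$. If $(P_k)$ were decreasing, then $P_2$ and $P_3$ would contradict \eqref{eq:between}, by \eqref{eq:miss}. By symmetry, $(Q_k)$ is not decreasing either.

Suppose that the sequences have constant roots $p$ and $q$, and choose $P_1\prec F\prec F'\prec Q_1^*$. The connected set $\overline{F^*}$ contains $q$ and misses $p$. As $q\notin P_k$, it follows that $P_k\subseteq F$ for every $k$. Likewise, every $Q_k$ is disjoint from $F'$. Then $F$ and $F'$ contradict \eqref{eq:between}.

By symmetry, we may now assume that $(P_k)$ is increasing, with union $P$. For an $(A,A')$-fork $\tau$, let $U(\tau)$ be the union of all branches $E$ that begin a chain $E\prec E'\prec E''$ in $\F(\tau)$. Clearly $P\subseteq U(\tau)$. If such an $E$ lay in no $P_k$, it would contain them all, and then $E$ and $E'$ would contradict \eqref{eq:between}, by \eqref{eq:miss}. Thus $U(\tau)=P$ for every fork $\tau$.

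If $\tau$ and $g\tau$ are both $(A,A')$-forks, it follows that $gP=P$. The second vertex $y$ of $\sigma$ lies in no $\widehat{P_k}$, so $P$ misses two of the points $y\xi_i$. Lemma \ref{lem:rigid} gives $g=1$. Hence each orbit of ordered triangles contains at most one fork, and there are finitely many forks.

\emph{Step 3: capping off.} For $S\in\mathcal L$, let $\Delta_S$ be the support of $\delta S$. By Lemma \ref{lem:cap}(2), there is a finitely supported $\theta_S$ with $\delta\theta_S=\delta S$. Consider the cochains whose coboundary agrees with $\delta S$ on $\Sigma$ and on the $\diam(\Delta_S)$-neighbourhood of $\Delta_S$. They form an open neighbourhood of $S$. Finitely many such neighbourhoods cover $\mathcal L$, and for large $n$ they contain all normalised translates of $S_n$.

The support of $\delta S_n$ is therefore covered by \emph{clusters} $g\Delta_S$, with $S$ taken from a fixed finite set, such that $\delta S_n$ agrees with $g\cdot\delta S$ on the $\diam(\Delta_S)$-neighbourhood of $g\Delta_S$. If two clusters meet, then the one of smaller diameter is contained in the other. So the maximal clusters partition the support.

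Adding the corresponding translates of the $\theta_S$, we obtain a finitely supported $\theta_n$ with $\delta\theta_n=\delta S_n$. Its support lies within a distance of the support of $\delta S_n$ that is bounded independently of $n$. For large $n$ it therefore misses $\gamma$. Then $S_n-\theta_n$ is a finitely supported cocycle with sum $1$ along $\gamma$.
\end{proof}

\begin{corollary}\label{cor:finite}
Given $x,y\in G$, only finitely many points are roots of branches $E$ with $x\in\widehat E$ and $y\notin\widehat E$.
\end{corollary}

\begin{proof}
Otherwise Lemma \ref{lem:nested} gives a strictly monotone sequence $(E_n)$ of such branches. Exchanging $x$ with $y$ and $E_n$ with $E_n^*$ if necessary, we may assume that it is increasing. Its union misses two of the points $y\xi_i$, say $y\xi_1$ and $y\xi_2$. For large $n$, Lemma \ref{lem:nested} shows that each of $yB_1$ and $yB_2$ either contains $E_n$ or is disjoint from it. They cannot both contain it. So the union of the $E_n$ misses one of these two open sets, contradicting Proposition \ref{prop:acc}.
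\end{proof}

\section{A subgroup without cut points}\label{sec:subgroup}

In this section we pass to a subgroup for which the cut points of $Z$ play no role. Given $H\leqslant G$, a subset $C\subseteq H$ and $r\geq1$, let $\partial_rC$ be the set of $x\in H$ such that the ball of radius $r$ about $x$ in $G$ meets both $C$ and $H\setminus C$.

\begin{definition}\label{def:uncut}
A subgroup $H\leqslant G$ is \emph{$r$-uncut} if the following holds for all $C\subseteq H$ and $\zeta\in\cG$. If each of $C$ and $H\setminus C$ accumulates at a point other than $\zeta$, then so does $\partial_rC$.
\end{definition}

\begin{proposition}\label{prop:uncut}
There is a non-elementary subgroup $H\leqslant G$ that is $r$-uncut for some $r$.
\end{proposition}

If $Z$ has no cut points, then $G$ itself is $1$-uncut by Lemma \ref{lem:values}. We assume for the rest of the section that it has a cut point.

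A \emph{direction} at a cut point $p$ is a quasi-component of $Z\setminus\{p\}$. We regard $p$ as part of the data of a direction. A direction is \emph{thick} if it contains the closure of a branch. Every branch contains a translate of the closure of a branch, so there are at least two thick directions at each cut point.

\begin{lemma}\label{lem:directions}
The following hold for any frame.
\begin{enumerate}
\item Each edge lies in the wall of $\widehat D$ for only finitely many directions $D$.
\item The stabiliser of a thick direction is infinite.
\item Every nontrivial element fixing a cut point is parabolic.
\item If $e_n$ is an edge in the wall of $\widehat{D_n}$, where $D_n$ is a direction at $p_n$, and $|e_n|\to\infty$, then $\rho(e_n^\pm,p_n)\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D$ be a direction at $p$, and let $x\in\widehat D$ and $y\notin\widehat D$. Some branch $E\supseteq D$ with root $p$ misses two of the points $y\xi_i$. By Corollary \ref{cor:finite}, there are finitely many possibilities for $p$. As $D$ is determined by $p$ and $x$, this proves (1).

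It follows that there are finitely many orbits of pairs $(D,e)$ with $e$ in the wall of $\widehat D$. In particular, the stabiliser of $D$ has finitely many orbits on this wall. If $D$ is thick, then $\widehat D$ and its complement are infinite, so the wall is infinite by Lemma \ref{lem:cap}(1). This proves (2).

Suppose that a loxodromic element fixes a cut point $p$. By (C2) and (2), some power of it preserves two distinct directions at $p$. Directions are closed in $Z\setminus\{p\}$, so both contain its other fixed point. This contradiction proves (3).

By (2) and (3), every cut point $p$ is fixed by a parabolic element. So (C4) gives $\rho(g,gp)\to0$ as $|g|\to\infty$. As there are finitely many orbits of pairs $(D,e)$, we obtain (4).
\end{proof}

We now choose the frame more carefully. A point $q$ \emph{separates} two other points if they lie in different directions at $q$.

\begin{lemma}\label{lem:frame}
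There are branches $B_1,B_2,B_3$ with disjoint closures such that no point separates two of their roots $p_1,p_2,p_3$.
\end{lemma}

\begin{proof}
Fix a branch $B_1$. By Proposition \ref{prop:acc}, there is a $\prec$-maximal branch $B_2$ among those whose closures miss $\overline{B_1}$. Suppose that $q$ separates $p_1$ from $p_2$. Each connected set $\overline{B_i^*}$ contains both roots, so $q$ lies in neither $\overline{B_1}$ nor $\overline{B_2}$. Some branch $E$ with root $q$ then satisfies $B_2\prec E$ and $\overline E\cap\overline{B_1}=\emptyset$, contradicting maximality.

Let $D$ be the direction at $p_1$ containing $\overline{B_2}$. Choose $h\neq1$ in its stabiliser, and put $B_3=hB_2$. As $h$ is parabolic, $p_3\neq p_2$. No point separates $p_3=hp_2$ from $p_1=hp_1$. The points $p_2$ and $p_3$ both lie in $D$, and any point other than $p_1$ that separated them would separate one of them from $p_1$.

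Finally, $\overline{B_3}\subseteq D$ misses $\overline{B_1}$. The branches $B_2$ and $B_3$ both miss $p_1$. If one were contained in the other, the root of the larger would separate $p_1$ from the root of the smaller. So their closures are disjoint by Lemma \ref{lem:nested}.
\end{proof}

Fix a frame in these branches. For each cut point $q$, let $D_q$ be the direction at $q$ containing the roots $p_i\neq q$. At least two of the sets $\overline{B_i}$ miss $q$, and so lie in $D_q$. Hence $D_q$ is thick and $1\in\widehat{D_q}$. Define
\[H=\bigcap_q\widehat{D_q},\qquad O_q=G\setminus\widehat{D_q},\]
and let $W_q$ be the wall of $O_q$. Let $\mathcal P$ be the set of cut points $p$ such that $p\in D_q$ for every cut point $q\neq p$. It contains $p_1$, $p_2$ and $p_3$.

\begin{lemma}\label{lem:block}
The set $H$ is a non-elementary subgroup of $G$, and the following hold.
\begin{enumerate}
\item For every cut point $q$, the limit set of $H$ lies in $D_q\cup\{q\}$.
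\item The group $H$ contains the stabiliser of $D_p$ for each $p\in\mathcal P$. It has finitely many orbits on pairs $(p,e)$ with $p\in\mathcal P$ and $e\in W_p$.
\item The set $G\setminus H$ is the disjoint union of the $O_p$ with $p\in\mathcal P$.
\item If $p_n\in\mathcal P$ are distinct and converge to $z$, then $W_{p_n}$ and $O_{p_n}$ converge uniformly to $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
A vertex $x$ lies in the hat of $xD_q$, and in the hat of no other direction at $xq$. So $x\in H$ if and only if $xD_q=D_{xq}$ for every $q$. Thus $H$ is the stabiliser of the family $(D_q)$, and it preserves $\mathcal P$.

A point outside $D_q\cup\{q\}$ lies in a branch disjoint from $D_q$, so the vertices near it lie in $O_q$. This proves (1).

For $p\in\mathcal P$, the family $(D_q)$ is determined by $D_p$, since its other members are the directions containing $p$. Hence any element taking $D_p$ to $D_{p'}$, with $p,p'\in\mathcal P$, lies in $H$. Together with Lemma \ref{lem:directions}(1), this proves (2). In particular, $H$ contains parabolic elements fixing $p_1$ and $p_2$, so it is non-elementary.

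Let $p,q\in\mathcal P$ be distinct. The set $Z\setminus D_p$ is a union of closures of branches with root $p$, so it is connected. It contains $p\in D_q$ and misses $q$, so it lies in $D_q$. Thus $D_p\cup D_q=Z$, and $O_p\cap O_q=\emptyset$.

Now let $x\notin H$. By Lemma \ref{lem:directions}(1), $x$ lies in $O_q$ for finitely many $q$. Choose one with $D_q$ minimal, and suppose that $q\notin D_{q'}$ for some cut point $q'\neq q$. Then $D_{q'}\cup\{q'\}$ lies in the closure of a branch with root $q'$ that misses $q$. This connected set contains two points of the frame, so it lies in $D_q$. Hence $D_{q'}\subsetneq D_q$ and $x\in O_{q'}$, contradicting minimality. So $q\in\mathcal P$, which proves (3).

In (4), the assertion about $W_{p_n}$ follows from Lemma \ref{lem:directions}(1) and (4). If the other assertion fails, then after passing to a subsequence there are $x_n\in O_{p_n}$ converging to some $z'\neq z$. For large $m$, the wall of $\bigcup_{n\geq m}O_{p_{2n}}$ does not accumulate at $z'$. This set contains $x_{2n}$ but not $x_{2n+1}$ for $n\geq m$, contradicting Lemma \ref{lem:values}.
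\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:uncut}]
For $p\in\mathcal P$ and $e\in W_p$, choose a ray $\gamma_{p,e}$ in $X$ that starts at the endpoint of $e$ in $\widehat{D_p}$ and converges to an interior point of $D_p$. Such a ray exists by (C3), and it eventually stays in $\widehat{D_p}$. We make these choices $H$-equivariantly. By Lemma \ref{lem:block}(2), there is $r\geq4$ such that every such $e$ lies within distance $r/4$ of $H$, and every edge of $\gamma_{p,e}\cap W_p$ lies within distance $r/2$ of $e$. We claim that $H$ is $(2r+1)$-uncut.

Suppose that $C\subseteq H$ and that $\partial_{2r+1}C$ accumulates at no point other than $\zeta$. We shall extend $\one_C$ to a function on $G$ whose wall has the same property.

Call an edge \emph{clean} if $\one_C$ is constant on the elements of $H$ within distance $r$ of it. The edges that are not clean accumulate at no point other than $\zeta$. For a clean edge of some $W_p$, call this constant its \emph{colour}. Two such edges within distance $r/2$ of each other have the same colour.

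Let $p\in\mathcal P\setminus\{\zeta\}$. As $W_p$ accumulates only at $p$, all but finitely many of its edges are clean. Let $\alpha_p$ be the restriction of $\delta\one_{O_p}$ to the clean edges of colour $1$. Then $\delta\alpha_p$ is finitely supported. By Lemma \ref{lem:cap}(2), there is $f_p\colon G\to R$ such that $\delta f_p=\alpha_p$ outside a finite set $Y_p$ of edges. If every edge of $W_p$ is clean, then $\alpha_p$ is a cocycle and we take $Y_p=\emptyset$. The boundary values of $f_p$ are locally constant on $Z\setminus\{p\}$. They are therefore constant on $D_p$, and we normalise them to be $0$ there.

Suppose that $e\in W_p\setminus Y_p$ is clean, that $\gamma_{p,e}$ misses $Y_p$, and that all edges of $\gamma_{p,e}\cap W_p$ are clean. These edges have a common colour, and $\delta\one_{O_p}$ has sum $0$ along the ray. So $f_p$ vanishes at the initial vertex of the ray. Its value at the other endpoint of $e$, which lies in $O_p$, is thus the colour of $e$.

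These suppositions hold for all but finitely many $e\in W_p$. Indeed, the rays $\gamma_{p,e}$ fall into finitely many orbits under the stabiliser of $D_p$, and their closures miss $p$, so they converge uniformly to $p$ as $|e|\to\infty$. If every edge of $W_p$ is clean, the suppositions hold for every $e\in W_p$.

Define $f\colon G\to R$ to be $\one_C$ on $H$, to be $f_p$ on $O_p$ for $p\in\mathcal P\setminus\{\zeta\}$, and to be $0$ on $O_\zeta$ if $\zeta\in\mathcal P$. By the above, the wall of $f$ is contained in the union of the following sets:
\begin{itemize}
\item the edges that are not clean;
\item the wall $W_\zeta$, if $\zeta\in\mathcal P$;
\item for each $p\in\mathcal P\setminus\{\zeta\}$ such that $W_p$ contains an edge that is not clean, a finite set of edges meeting $O_p$.
\end{itemize}
By Lemma \ref{lem:directions}(1) and (4), any sequence of distinct points $p$ of the last kind converges to $\zeta$. Lemma \ref{lem:block}(4) now shows that the wall of $f$ accumulates at no point other than $\zeta$.

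The boundary values of $f$ are therefore locally constant on $Z\setminus\{\zeta\}$. If $\zeta$ is not a cut point of $Z$, they are constant. If it is, they are constant on $D_\zeta$, which contains every limit point of $H$ other than $\zeta$. In either case, $C$ and $H\setminus C$ cannot both accumulate at points other than $\zeta$.
\end{proof}

\section{Local connectedness at infinity}\label{sec:local}

In this section we show that two suitable points of $Z$ cannot be separated by small sets. Let $H$ be a non-elementary $r$-uncut subgroup, and write $\partial C=\partial_rC$.

\begin{proposition}\label{prop:local}
There are distinct points $z_0,z_1\in Z$ with the following property. Every $\omega\in Z\setminus\{z_0,z_1\}$ has a closed neighbourhood $N$ in $Z$, missing $z_0$ and $z_1$, such that every locally constant function on $Z\setminus N$ takes the same value at $z_0$ and $z_1$.
\end{proposition}

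We measure the depth of a vertex $x$ by $\|b(x)\|^2$, which is its free effective resistance from $1$. The corresponding horofunctions are
\[\beta_\zeta(y)=\|b(y)\|^2-2v_y(\zeta),\qquad\zeta\in\cG,\ y\in G.\]
They depend continuously on $\zeta$. For $\zeta\in G$ we have $\beta_\zeta(y)=\|b(y)-b(\zeta)\|^2-\|b(\zeta)\|^2$, from which it follows that
\begin{equation}\label{eq:busemann}
\beta_{x^{-1}\zeta}(y)=\beta_\zeta(xy)-\beta_\zeta(x)
\end{equation}
for all $\zeta\in\cG$. By Proposition \ref{prop:holder}, for each $\epsilon>0$ there is $K_\epsilon$ such that
\begin{equation}\label{eq:gain}
\beta_\zeta(y)\geq\|b(y)\|^2-K_\epsilon\qquad\text{whenever }\rho(y,\zeta)\geq\epsilon.
\end{equation}

\begin{lemma}\label{lem:escape}
For every $L$ there is a function $\eta_L\colon G\to\R_{>0}$, tending to $0$ at infinity, with the following property. If $|x_n^{-1}x_{n+1}|\leq L$ and $\|b(x_{n+1})\|^2\geq\|b(x_n)\|^2+1$ for all $n\geq0$, then $x_n$ converges to a point of $Z$ within distance $\eta_L(x_0)$ of $x_0$.
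\end{lemma}

\begin{proof}
By Lemma \ref{lem:dipole}(2), $v_{x_n}(x_{n+1})\geq\|b(x_n)\|^2-L\geq n-L$. So $\rho(x_n,x_{n+1})\leq K\exp(cL-cn)$. For each fixed $m$, the distance $\rho(x_0,x_m)$ tends to $0$ as $|x_0|\to\infty$, uniformly over such sequences, by \eqref{eq:perspective}.
\end{proof}

The cocycle $b$ is unbounded on $H$. Otherwise the affine action of $H$ on $\nabla\D$ would fix a vector $\theta$. Then $b(h)=\theta-h\cdot\theta$ would converge edgewise to $\theta$ as $|h|\to\infty$, and $H$ would have a single limit point.

So there are $k_n\in H$ with $\|b(k_n)\|\to\infty$ that converge to some $\xi\in Z$. Choose $g\in H$ with $g\xi\neq\xi$, and put $\epsilon=\rho(\xi,g\xi)/4$. Let $h_1=k_n$ and $h_2=gk_n$ for some large $n$. By \eqref{eq:gain} and Proposition \ref{prop:convergence}, we can arrange the following.

\begin{itemize}
\item[(P1)] Every $\zeta\in\cG$ satisfies $\rho(\zeta,h_i)\geq\epsilon$ for some $i$.
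\item[(P2)] If $\rho(\zeta,h_i)\geq\epsilon$, then $\beta_\zeta(h_i)\geq1$.
\item[(P3)] Each $h\in\{h_1^{\pm1},h_2^{\pm1}\}$ maps $\cG\setminus B(h^{-1},\epsilon/4)$ into $B(h,\epsilon/4)$.
\end{itemize}

\begin{definition}
A pair $(\zeta,C)$, with $\zeta\in\cG$ and $C\subseteq H$, is \emph{admissible} if for every $x\in H$ there is $i$ such that $\rho(x^{-1}\zeta,h_i)\geq\epsilon$ and $\one_C(xh_i)=\one_C(x)$.
\end{definition}

The admissible pairs form a compact $H$-invariant subset of $\cG\times\{0,1\}^H$.

\begin{lemma}\label{lem:pingpong}
If $(\zeta,C)$ is admissible and $\partial C\neq\emptyset$, then $\partial C$ accumulates at a point other than $\zeta$.
\end{lemma}

\begin{proof}
Starting at any $x_0\in C$, admissibility gives a sequence $x_{n+1}=x_ns_n$ in $C$, with $s_n\in\{h_1,h_2\}$ and $\rho(x_n^{-1}\zeta,s_n)\geq\epsilon$. Its terms are distinct by (P2) and \eqref{eq:busemann}. By (P3), $x_{n+1}^{-1}\zeta\in B(s_n^{-1},\epsilon/4)$, so $\rho(s_{n+1},s_n^{-1})\geq3\epsilon/4$. Downward induction on $n$, using (P3), now shows that $s_n\cdots s_m\in B(s_n,\epsilon/4)$ for all $n\leq m$.

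In particular, the points $x_0^{-1}x_m$ with $m\geq1$ stay at distance at least $3\epsilon/4$ from $x_0^{-1}\zeta$. So $C$ accumulates at a point other than $\zeta$. The same holds for $H\setminus C$, and we conclude because $H$ is $r$-uncut.
\end{proof}

The next lemma is a maximum principle for admissible pairs. Recall that points of $\cG$ are cochains, so they have a norm in $[0,\infty]$.

\begin{lemma}\label{lem:maximum}
There is $L$ such that, for every admissible pair $(\zeta,C)$ and every $x\in\partial C$, there is $x'\in\partial C$ with $|x^{-1}x'|\leq L$ and $\beta_\zeta(x')>\beta_\zeta(x)+1$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the compact set of admissible pairs with $1\in\partial C$. By \eqref{eq:busemann} and compactness, it suffices to show that $\beta_\zeta$ is unbounded above on $\partial C$ for every $(\zeta,C)\in\mathcal A$.

Given $(\zeta,C)\in\mathcal A$, Lemma \ref{lem:pingpong} provides $y_n\in\partial C$ converging to some $z\in Z\setminus\{\zeta\}$. After passing to a subsequence, $y_n^{-1}(\zeta,C)$ converges to a pair $(\zeta',C')\in\mathcal A$, which we call a \emph{blow-up} at $z$. By Proposition \ref{prop:convergence}, we also have $y_n^{-1}\to\zeta'$. If $x\in\partial C'$, then $y_nx\in\partial C$ for large $n$, and $y_nx\to z$. Define the \emph{radius} of a pair by
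\[\mathrm{rad}(\zeta,C)=\sup_{x\in\partial C}\|b(x)-\zeta\|^2\in[0,\infty].\]
By Fatou's lemma, this is lower semicontinuous on $\mathcal A$.

Suppose that $\beta_\zeta\leq T$ on $\partial C$ for some pair in $\mathcal A$, and take a blow-up. By \eqref{eq:gain}, there is $T'$ such that, for each $x\in\partial C'$ and all large $n$,
\[\|b(x)-b(y_n^{-1})\|^2=\|b(y_nx)\|^2\leq T'.\]
Hence $\mathrm{rad}(\zeta',C')\leq T'$. So the radius attains a finite minimum on $\mathcal A$.

Now let $(\zeta,C)$ attain this minimum, and take a blow-up $(\zeta',C')$ at $z$. For $x\in\partial C'$, consider the cochains
\[\theta_n=b(y_nx)-\zeta=y_n\cdot\big(b(x)-y_n^{-1}\zeta\big).\]
For large $n$ they satisfy $\|\theta_n\|^2\leq\mathrm{rad}(\zeta,C)$. They converge edgewise to $z-\zeta$, while $y_n^{-1}\cdot\theta_n$ converges edgewise to $b(x)-\zeta'$. Any finite set of edges is eventually disjoint from its translate by $y_n$, so
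\[\|z-\zeta\|^2+\|b(x)-\zeta'\|^2\leq\mathrm{rad}(\zeta,C).\]
As $z\neq\zeta$, the blow-up has strictly smaller radius, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
For each $x\in H$, use (P1) to choose $x^+=xh_i$ with $\rho(x^{-1},h_i)\geq\epsilon$. By (P2) and \eqref{eq:busemann}, $\|b(x^+)\|^2\geq\|b(x)\|^2+1$. Lemma \ref{lem:escape} shows that the sequence $x,x^+,x^{++},\dots$ converges to a point $\pi(x)\in Z$, and that $\rho(x,\pi(x))\to0$ as $|x|\to\infty$. As $H$ is non-elementary, there are $x_0,x_1\in H$ for which the points $z_i=\pi(x_i)$ are distinct.

Suppose that the conclusion fails at $\omega$. Then there are closed balls $N_n$ shrinking to $\omega$, and locally constant functions $f_n$ on $Z\setminus N_n$ with $f_n(z_0)\neq f_n(z_1)$. Put
\[C_n=\{x\in H:\pi(x)\notin N_n\text{ and }f_n(\pi(x))=f_n(z_0)\}.\]
As $\pi(x^+)=\pi(x)$, the pair $(1,C_n)$ is admissible. As $f_n$ is locally constant, $\partial C_n$ accumulates only at points of $N_n$.

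Let $x\in\partial C_n$. Applying Lemma \ref{lem:maximum} repeatedly, we obtain a sequence in $\partial C_n$ that starts at $x$ and satisfies the hypotheses of Lemma \ref{lem:escape}. Its limit lies in $N_n$. Hence $\rho(x,N_n)\leq\eta_L(x)$, where $L$ does not depend on $n$.

Let $C$ be a subsequential limit of the $C_n$. Every $x\in\partial C$ satisfies $\rho(x,\omega)\leq\eta_L(x)$, so $\partial C$ accumulates at no point other than $\omega$. On the other hand, $C$ contains $x_0,x_0^+,\dots$ and $H\setminus C$ contains $x_1,x_1^+,\dots$. These sets therefore accumulate at $z_0$ and $z_1$ respectively. This contradicts the fact that $H$ is $r$-uncut.
\end{proof}

\section{Vanishing of the first $\ell^2$-Betti number}\label{sec:vanishing}

We can now complete the argument by breaking a generic level set into small pieces.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We continue under Convention \ref{conv}. Let $z_0$ and $z_1$ be as in Proposition \ref{prop:local}, and choose a dipole $u$ with $u(z_0)<u(z_1)$. For an edge $e$, let $n_e(s,t)$ be the number of triangles that meet both the wall of $\{u>s\}$ and the wall of $\{u_e>t\}$ in an edge. By \eqref{eq:osc},
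\[\iint n_e(s,t)\,ds\,dt=\sum_\sigma\osc_\sigma u\cdot\osc_\sigma u_e<\infty.\]
So we may fix $s\in(u(z_0),u(z_1))$ such that, for every $e$, the number $n_e(s,t)$ is finite for almost every $t$.

Put $A=\{u>s\}\subseteq G$. Its wall accumulates only on the compact set $Z_s=\{z\in Z:u(z)=s\}$, which misses $z_0$ and $z_1$. By the Lebesgue number lemma, there is $\eta>0$ such that every nonempty subset of $Z_s$ of diameter at most $\eta$ lies in one of the neighbourhoods given by Proposition \ref{prop:local}.

Choose finitely many sets $\{u_e>t\}$, with $n_e(s,t)<\infty$, such that the partition of $G$ they generate has cells $G_1,\dots,G_m$ of $\rho$-diameter at most $\eta$. Let $\alpha_i$ be the restriction of $\delta\one_A$ to the edges whose endpoint in $A$ lies in $G_i$. If $\delta\alpha_i$ is nonzero on a triangle, then that triangle meets $A$, $G\setminus A$ and two different cells. There are finitely many such triangles. By Lemma \ref{lem:cap}(2), there is $f_i\colon G\to R$ such that $\delta f_i=\alpha_i$ outside a finite set.

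The wall of $f_i$ accumulates only on a subset of $Z_s$ of diameter at most $\eta$. By Lemma \ref{lem:values} and Proposition \ref{prop:local}, $f_i$ has the same boundary value at $z_0$ and $z_1$. The function $\one_A-\sum_if_i$ has finite wall, so it is constant outside a finite set. Hence $\one_A$ also has the same boundary value at $z_0$ and $z_1$. But these values are $0$ and $1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:singer}]
A $\PD^n$ group $G$ is torsion-free and of type $\FP$, and $H^i(G;\Z[G])=0$ for $i<n$. For $n\geq3$, Theorem \ref{thm:main} gives $\bt_1(G)=0$. We also have $\bt_0(G)=0$, as $G$ is infinite. After passing to the orientation-preserving subgroup, the dual of a finite projective resolution of $\Z$ is again such a resolution, so $\bt_i(G)=\bt_{n-i}(G)$. This proves the first assertion, and parts (1) and (2).

If $M$ is a closed aspherical $4$-manifold, then (2) and the $\ell^2$-Euler--Poincar\'e formula \cite[Theorem 1.35]{Lueck} give $\chi(M)=\bt_2(\pi_1(M))\geq0$. If $M$ is oriented, then its signature equals the $\ell^2$-signature of its universal cover. This is due to Atiyah \cite{Atiyah} for smooth manifolds and to L\"uck--Schick \cite{LS} for topological ones. The absolute value of the $\ell^2$-signature is at most $\bt_2(\pi_1(M))$, so $|\sigma(M)|\leq\chi(M)$.
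\end{proof}

\end{document}
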